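\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Theta bounds at all scales and real zeros of Epstein zeta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every sufficiently large dimension we find a lattice whose theta function lies below the Siegel mean at all scales simultaneously. Its Epstein zeta function has no positive real zero. This answers a question of Sarnak and Str\"ombergsson. The main tool is a formula for moments of growing order of sums over a random lattice and its dual.
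\end{abstract}

\maketitle

\section{Introduction}

We look for one lattice which is better than average for all Gaussians at once. For a lattice $L\subset\R^n$ of covolume one, set
\[
\Theta_L(y)=\sum_{v\in L}e^{-\pi y|v|^2},\qquad E(L,s)=\sum_{v\in L\setminus\{0\}}|v|^{-2s}.
\]
The Epstein zeta function $E(L,s)$ continues meromorphically, with a single pole at $s=n/2$. By Siegel's theorem \cite{Sie}, the mean of $\Theta_L(y)$ over all lattices is $1+y^{-n/2}$. So for each $y$ some lattice beats this value, but the lattice may depend on $y$. We remove this dependence.

\medskip
\begin{center}
\fbox{\parbox{.9\textwidth}{
In every sufficiently large dimension there is a lattice $L$ with these properties.

\medskip
$\bullet$ \textit{Theta function}: $\Theta_L(y)<1+y^{-n/2}$ for all $y>0$.

\medskip
$\bullet$ \textit{Epstein zeta function}: $E(L,s)$ has no zero in $(0,\infty)$.

\medskip
$\bullet$ \textit{Energy}: at every density, $L$ beats the mean for every integrable, completely monotone potential.
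}}
\end{center}
\medskip

Sarnak and Str\"ombergsson \cite{SS} observed that a lattice which minimizes $E(\cdot,s)$ for all $s>0$ has no zero in $(0,\infty)$. They asked whether lattices without such zeros exist in large dimensions. S\"odergren \cite{Sod} proved that a random lattice has no zero in $[(\frac14+\eps)n,\infty)$ with probability bounded away from $0$. He also showed that the probability tends to $0$ if the interval is extended to the central point $n/4$. Thus the lattices we need are rare. As far as we know, their existence was open even for infinitely many $n$.

The plan of our proof has a parallel in the work of Faulhuber and Shafkulovska \cite{FS} on Gabor frame bounds. They control lattice sums over the whole range of a dilation parameter with three devices. A sum is split into terms which a reflection of the parameter exchanges. The outer ranges are removed by monotonicity (cut-offs). What remains is handled by convexity or interval estimates. We use the reflection $y\mapsto1/y$, cut-offs at $y=1/e$ and $y=e$, and interval estimates in between. Our lattice is not explicit, so the last step needs a new ingredient. This is a formula for moments of order up to $n^{2/3}$, which lets us bias a random lattice towards the rare event.

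Section \ref{sec:results} states the results. Sections \ref{sec:notation} and \ref{sec:prep} collect background and tools. We prove the moment formula in Section \ref{sec:moments}, perform the cut-offs in Section \ref{sec:cut}, and treat the remaining interval in Section \ref{sec:interval}.

\section{The results}\label{sec:results}

\subsection{The theta function}

\begin{theorem}\label{thm:main}
There is an $n_0$ such that for every $n\ge n_0$ the inequality
\begin{equation}\label{eq:main}
\Theta_L(y)<1+y^{-n/2}\qquad\text{for all }y>0
\end{equation}
holds on a non-empty open set of lattices $L\subset\R^n$ of covolume one.
\end{theorem}

By Poisson summation, \eqref{eq:main} passes from $L$ to the dual lattice $L^*$. We do not compute $n_0$ and make no claim for smaller dimensions.

\subsection{The Epstein zeta function}
For $0<s<n/2$, Riemann's continuation reads
\[
\pi^{-s}\Gamma(s)E(L,s)=\int_0^\infty\big(\Theta_L(y)-1-y^{-n/2}\big)\,y^{s-1}\,dy .
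\]
For $s>n/2$ the defining series is positive. Lattices whose Gram matrix is a multiple of an integer matrix are dense. Hence Theorem \ref{thm:main} gives the answer to the question in \cite{SS}.

\begin{corollary}
For every $n\ge n_0$ there is a lattice $L\subset\R^n$ with $E(L,s)<0$ for all $0<s<n/2$. In particular, $E(L,s)$ has no zero in $(0,\infty)$. The lattice can be chosen similar to an integral lattice.
\end{corollary}

\subsection{Energies and frame bounds}
A completely monotone function is a positive mixture of exponentials. Integrating \eqref{eq:main} gives the next statement.

\begin{corollary}
Let $L$ satisfy \eqref{eq:main}. If $p\ne0$ is completely monotone and $p(|x|^2)$ is integrable, then
\[
\sum_{v\in L\setminus\{0\}}p(t|v|^2)<\int_{\R^n}p(t|x|^2)\,dx\qquad\text{for all }t>0 .
\]
\end{corollary}

The same lattice controls a whole family of Gabor systems with window $2^{n/4}e^{-\pi|x|^2}$.

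\begin{corollary}
Let $L$ satisfy \eqref{eq:main} and let $a,b>0$. Put $\delta=(1+(\sqrt2a)^n)(1+(\sqrt2b)^n)-1$. The spectral bounds $A,B$ of the Gaussian Gabor frame operator over $aL\times bL^*$ satisfy
\[
1-\delta<(ab)^nA\le(ab)^nB<1+\delta .
\]
\end{corollary}

Indeed, Janssen's representation \cite{Gro} writes $(ab)^n$ times this operator as the identity plus a series of unitary operators. The moduli of the coefficients of that series add up to $\Theta_L(\frac1{2b^2})\Theta_{L^*}(\frac1{2a^2})-1<\delta$.

\section{Notation and preliminaries}\label{sec:notation}

Throughout, $n$ is large, and $c,C$ are positive constants which do not depend on $n$ and may change from line to line. We fix
\[
M=n^{1/100},\qquad R=n^{1/20}.
\]
For $x\in\R^n$, let $V=V(x)$ be the volume of the ball of radius $|x|$. We also use the radial variables
\[
m=m(x)=|x|\sqrt{2\pi e/n},\qquad u=\log(V/M).
\]
Stirling's formula gives $V=v_nm^n$ with $v_n\asymp n^{-1/2}$. For radial integrands, $dx=V\,du$. A dot denotes the derivative of a radial function with respect to $\pi|x|^2=nm^2/(2e)$.

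The Fourier transform is $\wh f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}dx$. For a radial Schwartz function $f$ we put
\[
X(f)=X_L(f)=\sum_{v\in L\setminus\{0\}}f(v)-\int f .
\]
Poisson summation says that $X_L(f)=X_{L^*}(\wh f\,)$. The Gaussians
\[
\gamma_y(x)=(2y)^{n/4}e^{-\pi y|x|^2}
\]
satisfy $\|\gamma_y\|_2=1$ and $\wh\gamma_y=\gamma_{1/y}$. Inequality \eqref{eq:main} means that $X_L(\gamma_y)<0$ for all $y>0$.

We call real radial Schwartz functions $f$, which may depend on $n$ and on parameters, \emph{admissible} if, with a uniform constant $C$,
\[
|f|+|\dot f|+|\wh f|+|\dot{\wh f}|\le n^C\omega,\qquad \omega=\min\{1,\ m^{-n/2},\ R^nm^{-3n/2}\}.
\]
Note that $\|\omega\|_2\le n$.

Let $\E$ be the mean for the $SL_n(\R)$-invariant probability measure on lattices of covolume one. We use the following classical results.

\begin{enumerate}[(A)]
\item (Siegel \cite{Sie}, Rogers \cite{Rog}.) Let $1\le r<n$ and let $F\ge0$ be a Borel function on $(\R^n)^r$. The sum of $F$ over all linearly independent $r$-tuples in $L$ has mean $\int F$.
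\item (Edmonds \cite{Edm}.) A family of vectors indexed by a finite set $S$ contains two disjoint bases of its span if $|S\setminus A|\ge2(\rk S-\rk A)$ for all $A\subset S$.
\item (\cite{Wat}.) For $\nu>0$, the Bessel function satisfies $|J_\nu|\le1$ on $[0,\infty)$. For $0<z\le1$ and $w=\sqrt{1-z^2}$, one has $|J_\nu(\nu z)|\le\big(ze^w/(1+w)\big)^\nu$.
\end{enumerate}

Lattices which minimize $\Theta_L(y)$ for all $y$ are known in dimension $2$ \cite{Mon} and in dimensions $8$ and $24$ \cite{CKMRV}. In large dimensions, Terras \cite{Ter} showed that a short lattice vector forces a real zero of $E(L,s)$. Bounds on $\Theta_L$ for all lattices without dense sublattices are the subject of the reverse Minkowski theorem \cite{RS,LRR}. These have to cover $\Z^n$ and so cannot reach \eqref{eq:main}.

The expansion of moments by means of (A) is due to Rogers \cite{Rog}, and its convergence to Schmidt \cite{Sch}. Kim \cite{Kim} studied short vectors through moments of growing order. Gargava, Serban and Viazovska \cite{GSV} estimated such expansions by heights. Str\"ombergsson and S\"odergren \cite{StSo} found a mean value formula for $L$ and $L^*$ together and obtained the joint Poisson limit of their short vectors. We need growing order, both lattices, and balls of exponentially large volume at the same time.

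\section{Preparations}\label{sec:prep}

\subsection{Radial Fourier transforms}

\begin{lemma}
Let $h$ be a radial Schwartz function. At a point $\xi$ with $m(\xi)=\mu$ we have
\begin{align}
|\wh h|+|\dot{\wh h}|&\le\int(1+m^2)|h|\,dx,\label{eq:F1}\\
|\wh h|+|\dot{\wh h}|&\le n(1+\mu)\mu^{-n/2}\int(m+m^2)V^{1/2}|h|\,du,\label{eq:F2}\\
|\wh h|&\le e^{-cn}\|h\|_1+\int_{m\le1/2}|h|\,dx&&(\mu\ge\tfrac12),\label{eq:F3}\\
|\wh h|&\le n\mu^{-n/2}\int\big(e^{-cn}+\mathbf 1_{m\ge21/20}\big)\,mV^{1/2}|h|\,du&&(\mu\le\tfrac54).\label{eq:F4}
\end{align}
\end{lemma}

\begin{proof}
Let $\nu=n/2-1$ and $\Omega_\nu(z)=\Gamma(\nu+1)(2/z)^\nu J_\nu(z)$. Then
\[
\wh h(\xi)=\int h\,\Omega_\nu(nm\mu/e)\,dx,\qquad
\dot{\wh h}(\xi)=-\frac1e\int h\,m^2\,\Omega_{\nu+1}(nm\mu/e)\,dx .
\]
The kernels are spherical means of characters, which gives \eqref{eq:F1}. For $\nu'\in\{\nu,\nu+1\}$, Stirling's formula gives
\[
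|\Omega_{\nu'}(nm\mu/e)|\le C\sqrt n\,(m\mu)^{-\nu'}|J_{\nu'}(nm\mu/e)|.
\]
Now \eqref{eq:F2} follows from (C). So does \eqref{eq:F4}, because $m\mu\le\frac{21}{16}$ implies $nm\mu/e\le0.97\nu$. Finally, (C) gives $|\Omega_\nu(\nu z)|\le C\sqrt n\,(2e^{w-1}/(1+w))^\nu$, where we take $w=0$ for $z\ge1$. The base increases with $w$ and equals $1$ at $w=1$. So the kernel is at most $e^{-cn}$ for $m\mu\ge\frac14$, which proves \eqref{eq:F3}.
\end{proof}

\subsection{A smooth step}
Let $\kappa(u)$ be the positive multiple of $\int e^{-t^{40}}e^{itu}dt$ with $\int\kappa^2=1$. It is real and even. A shift of the contour shows that $\kappa$ and its derivatives decay faster than every exponential. Put $\psi(u)=\int_u^\infty\kappa^2$. This function decreases from $1$ to $0$, and
\[
\psi(u)+\psi(-u)=1,\qquad \psi(u)\le C_Ae^{-Au}\quad\text{for every }A>0 .
\]
The same shift shows that the Fourier transform of $e^{-3u/2}\kappa$ is $O(e^{-ct^{40}})$. By convolution, so is that of $e^{-3u}\kappa^2$. After one integration we get
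\begin{equation}\label{eq:psi}
1-\psi(u)=\psi(-u)=\int_\R p(t)e^{(3+it)u}\,dt,\qquad |p(t)|\le Ce^{-ct^{40}}.
\end{equation}
We use smooth versions of the balls of volume $M$ and $M^2$, namely
\[
\chi(x)=\psi(u),\qquad \chi_*(x)=\psi(u-\log M).
\]

\subsection{Counting rational matrices}
Let $Q\in\Q^{r_2\times r_1}$. We write $N(Q)$ for the index of $\Z^{r_1}$ in the group generated by $\Z^{r_1}$ and the rows of $Q$. Equivalently, $N(Q)$ is the index of $\{x\in\Z^{r_1}:Qx\in\Z^{r_2}\}$ in $\Z^{r_1}$.

A positive definite matrix $\Sigma$ makes $\Z^r$ a Euclidean lattice. Let $\delta(\Sigma)$ be the supremum of $\prod_i\min\{1,d_i\}$ over all its bases, where the $d_i$ are the Gram--Schmidt lengths.

\begin{lemma}\label{lem:count}
Let $r_1,r_2\le k\le n^{2/3}$, $s\ge n/5$ and $n^{-9/10}\le\eps\le1$. For positive definite $\Sigma_1,\Sigma_2$, put
\[
H(Q)=N(Q)\det(1+\eps\,\Sigma_1Q^T\Sigma_2Q)^{1/2}.
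\]
Then $\sum_QH(Q)^{-s}\le2^k\big(\delta(\Sigma_1)\delta(\Sigma_2)\big)^{-k}$.
\end{lemma}

\begin{proof}
We first check that, for $s'\ge n/6$,
\begin{equation}\label{eq:two}
\sum_{q\ge1}\sum_{z\in\Z^{r_1}}(q^2+\eps|z|^2)^{-s'/2}\le\zeta(s'/2)\sum_{z}(1+\eps|z|^2)^{-s'/4}\le2 .
\end{equation}
At most $\min\{(2k+1)^\ell,(3\ell)^k\}$ vectors have $|z|^2=\ell\ge1$. For $\eps\ell\le1$ use the first bound and $\eps s'\ge n^{1/10}/6$. For $\eps\ell>1$ use the second bound and $k\log n=o(n)$. The terms with $z\ne0$ then contribute $o(1)$.

Poisson summation gives two standard facts about a Euclidean lattice $\Gamma$. The Gaussian sum over a translate of $\Gamma$ is at most $\Theta_\Gamma$. For an invertible contraction $A$, we have $\Theta_{A\Gamma}\le\Theta_\Gamma/|\det A|$. Applied along a basis of $\Gamma_0=(\Z^{r_1},\Sigma_1)$, they give $\Theta_{\Gamma_0}\le\Theta_{\Z^{r_1}}/\delta(\Sigma_1)$.

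Choose any basis of $(\Z^{r_2},\Sigma_2)$, numbered in reverse order, with Gram--Schmidt lengths $d_j$. View the rows $Q_j$ of $Q$ as vectors in $\Gamma_0\otimes\R$. Then $Q^T\Sigma_2Q=\sum_jd_j^2\,Q_j'\otimes Q_j'$, where $Q_j'-Q_j$ is a fixed linear combination of the earlier rows. Put
\[
\Gamma_j=\Gamma_{j-1}+\Z Q_j,\qquad A_j=1+\eps\sum_{i\le j}d_i^2\,Q_i'\otimes Q_i',\qquad H_j=[\Gamma_j:\Gamma_0]\det A_j^{1/2}.
\]
Thus $H_0=1$ and $H_{r_2}=H(Q)$. With $q=[\Gamma_j:\Gamma_{j-1}]$,
\[
H_j^2=H_{j-1}^2\big(q^2+\eps|d_jA_{j-1}^{-1/2}qQ_j'|^2\big).
\]
Given $q$ and the earlier rows, $qQ_j'$ lies in a fixed translate of $\Gamma_{j-1}$. By the two facts, the Gaussian sum over the image of this translate under $d_jA_{j-1}^{-1/2}$ is at most
\[
\min\{1,d_j\}^{-k}\,H_{j-1}\,\delta(\Sigma_1)^{-1}\,\Theta_{\Z^{r_1}}
\]
at every parameter. The function $t\mapsto(q^2+\eps t)^{-s'/2}$ is a positive mixture of exponentials. Hence \eqref{eq:two} yields
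\[
\sum_{Q_j}H_j^{-s'}\le2\min\{1,d_j\}^{-k}\,\delta(\Sigma_1)^{-1}H_{j-1}^{-(s'-1)}.
\]
We sum over the rows from the last to the first. The exponent stays above $s-k\ge n/6$.
\end{proof}

\section*{Proofs}

\section{The moments}\label{sec:moments}

\begin{proposition}\label{pro:cum}
Let $f_1,\dots,f_k$ be admissible, with $2\le k\le n^{2/3}$. Up to an error of at most $\exp(-cn^{9/10})$, the joint cumulant of $X(f_1),\dots,X(f_k)$ equals
\[
2\int f_1f_2\quad(k=2),\qquad 2^{k-1}\Big(\int f_1\cdots f_k+\int\wh f_1\cdots\wh f_k\Big)\quad(k\ge3).
\]
\end{proposition}

\subsection{The expansion}
Let $W\subset\Q^k$ be a subspace of dimension $r$, and let the columns of $B$ be a basis of $W\cap\Z^k$. The rows of $B$ then generate $\Z^r$. Put
\[
\I_W=\int_{(\R^n)^r}\prod_{i=1}^kf_i\big((Bx)_i\big)\,dx .
\]
Each element of $L^k$ equals $Bx$ for a unique $W$ and a unique linearly independent $x\in L^r$. So (A) gives
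\[
\E\prod_i\sum_{v\in L}f_i(v)=\sum_W\I_W .
\]
This converges absolutely. Indeed, a largest $r\times r$ minor of $B$ presents $W$ as the graph of a matrix $U$, and this minor is $\pm N(U)$. For fixed $n$ and $f_i$, the integral of the absolute values is $O(N(U)^{-n})$. Moreover $\det(1+U^TU)\le2^k$ by Cauchy--Binet, so Lemma \ref{lem:count} applies.

Every $W$ splits uniquely into indecomposable summands along a partition of the coordinates, and $\I_W$ factors accordingly. Hence the cumulant in question is the sum of $\I_W$ over all indecomposable $W$.

We call $W$ \emph{principal} if $W$ or $W^\perp$ is spanned by a vector in $\{\pm1\}^k$. There are $2^{k-1}$ subspaces of each kind, and the two kinds coincide for $k=2$. They give the main terms. It remains to bound the other indecomposable $W$.

\subsection{Splitting between the lattice and its dual}
For $A\subset\{1,\dots,k\}$, let $\rk A$ and $\rk^*A$ be the dimensions of the projections of $W$ and $W^\perp$ to $\Q^A$. Choose a set $S_1$ which maximizes $|A|-2\rk A$. Since $\rk^*A=|A|+\rk A^c-\dim W$, its complement $S_2$ maximizes $|A|-2\rk^*A$.

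Let $W_1$ be the projection of $W$ to $\Q^{S_1}$, and $W_2$ that of $W^\perp$ to $\Q^{S_2}$. Denote their dimensions by $r_1,r_2$ and their basis matrices by $B_1,B_2$. By (B), the rows of each $B_\alpha$ contain two disjoint bases of $\Q^{r_\alpha}$. There is a unique $Q\in\Q^{r_2\times r_1}$ with
\[
W=\{(B_1x,z):B_2^Tz=Qx\}.
\]
The matrix $B_2^T$ maps $\Z^{S_2}$ onto $\Z^{r_2}$. So the points of $W\cap\Z^k$ have their $x$-coordinates in a lattice of index $N(Q)$, and all of its points occur. Fourier inversion in the fibres gives
\begin{equation}\label{eq:mixed}
\I_W=N(Q)^{-n}\iint\prod_{i\in S_1}f_i\big((B_1x)_i\big)\prod_{i\in S_2}\wh f_i\big((B_2\xi)_i\big)\,e^{2\pi i\tr(\xi^TQx)}\,dx\,d\xi .
\end{equation}

\subsection{Reduction to Gaussians}
Regard each of the $k$ factors in \eqref{eq:mixed} as an even function of $s=\pi|\cdot|^2$. Split it by the hat functions $\max\{0,1-|s-\ell|\}$, $\ell=0,1,2,\dots$. Fix one index $\ell_i$ for each factor, and put
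\[
m_i=\max\big\{1,\sqrt{2e(\ell_i+1)/n}\big\},\qquad\rho_i=\max\{1,m_i/R\}.
\]
The $i$-th piece and its derivative are at most $n^C(m_i\rho_i^2)^{-n/2}$.

For $\alpha\in\{1,2\}$, let $v_i$, $i\in S_\alpha$, be the rows of $B_\alpha$. Let $\Sigma_\alpha$ be the positive definite matrix of largest determinant with $v_i\Sigma_\alpha v_i^T\le m_i^2$ for all $i\in S_\alpha$. Lagrange multipliers give
\[
\Sigma_\alpha^{-1}=\sum_{i\in S_\alpha}t_i\,v_i^Tv_i,
\]
where $t_i\ge0$, and $t_i=0$ unless the $i$-th constraint is an equality. It follows that $\sum_{S_\alpha}t_im_i^2=r_\alpha$ and $t_i\le t_im_i^2\le1$.

We multiply the $i$-th piece by $e^{et_is}$ and apply Fourier inversion in $s$. The piece is Lipschitz and its support has length at most $2$. Therefore it equals
\[
\int_\R\phi_i(\theta)\,e^{-(et_i+\mathrm i\theta)s}\,d\theta,\qquad\|\phi_i\|_1\le n^C(m_i\rho_i^2)^{-n/2}e^{nt_im_i^2/2}.
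\]
For fixed frequencies $\theta$, the integral in \eqref{eq:mixed} is now Gaussian. Its modulus is $|\det A|^{-n/2}$, where $A$ is complex symmetric with real part $e\Sigma_1^{-1}\oplus e\Sigma_2^{-1}$ and off-diagonal block $-\mathrm iQ$. Let $Y=(\operatorname{Re}A)^{-1/2}(\operatorname{Im}A)(\operatorname{Re}A)^{-1/2}$. Then
\[
|\det A|=\det(\operatorname{Re}A)\det(1+Y^TY)^{1/2}.
\]
The last determinant is the sum of the squares of all minors of $Y$. It can only decrease if we replace $Y$ by its block $-e^{-1}\Sigma_2^{1/2}Q\Sigma_1^{1/2}$. The powers $e^{nr_\alpha/2}$ cancel. So the chosen pieces contribute at most
\begin{equation}\label{eq:w}
n^{Ck}w^{n/2},\qquad w=\frac{\beta_1\beta_2}{H(Q)},\qquad\beta_\alpha=\frac{\det\Sigma_\alpha}{\prod_{i\in S_\alpha}m_i\rho_i^2},
\end{equation}
to $|\I_W|$. Here $H$ is as in Lemma \ref{lem:count} with $\eps=e^{-2}$. If $S_\alpha$ is empty, then $\beta_\alpha=1$.

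From now on the $v_i$ are measured with $\Sigma_\alpha$. They satisfy $|v_i|\le m_i$ and generate a lattice $\Gamma$ of covolume $\Delta=\det\Sigma_\alpha^{1/2}$. Let $I,J\subset S_\alpha$ index two disjoint bases of its span, and put $\delta_I=\Delta/\prod_{i\in I}m_i$. Then
\begin{equation}\label{eq:beta}
\beta_\alpha=\delta_I\delta_J\prod_{i\in S_\alpha\setminus(I\cup J)}m_i^{-1}\prod_{i\in S_\alpha}\rho_i^{-2},\qquad
\delta_I=\frac{\big|\det(v_i/|v_i|)_{i\in I}\big|}{[\Gamma:\sum_I\Z v_i]}\prod_{i\in I}\frac{|v_i|}{m_i}.
\end{equation}
All factors here are at most $1$, by Hadamard's inequality. A basis of $\Gamma$ adapted to the flag of $(v_i)_{i\in I}$ has Gram--Schmidt lengths $d_i\le m_i$ with product $\Delta$. Hence
\begin{equation}\label{eq:delta}
\beta_\alpha\le\delta_I\le\delta(\Sigma_\alpha).
\end{equation}

\subsection{The gap}

\begin{lemma}\label{lem:gap}
If $W$ is indecomposable and not principal, then $w\le1-cR^{-2}$.
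\end{lemma}

\begin{proof}
Suppose that $w>1-\eta$, where $\eta=cR^{-2}$ and $c$ is small. Then $1/H(Q)$ and all factors in \eqref{eq:beta} exceed $1-\eta$. In particular, $(v_i)_I$ and $(v_j)_J$ are bases of $\Gamma$, and their vectors have lengths in $[1-\eta,2R]$.

Normalize either basis to unit vectors. The eigenvalues $\lambda$ of its Gram matrix have mean $1$ and product at least $(1-\eta)^2$. So $\sum(\lambda-1-\log\lambda)\le3\eta$, and each $\lambda$ is $1+O(\sqrt\eta)$.

Write $v_j=\sum_{i\in I}U_{ji}v_i$ for $j\in J$. Both $U$ and $U^{-1}$ are integer matrices. The transition matrix of the normalized bases is $\tilde U_{ji}=U_{ji}|v_i|/|v_j|$, and it satisfies $\|\tilde U^{-1}-\tilde U^T\|\le C\sqrt\eta$. If $U_{ji}\ne0$, then $|\tilde U_{ji}|\ge1/(4R)>C\sqrt\eta$. So $(U^{-1})_{ij}$ is non-zero and has the sign of $U_{ji}$. Since $\sum_iU_{ji}(U^{-1})_{ij}=1$, each $v_j$ equals $\pm v_i$ for some $i\in I$.

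The same holds for the rows outside $I\cup J$. They are non-zero because $W$ is indecomposable, and their length is at most $1/(1-\eta)$, whereas
\begin{equation}\label{eq:orth}
\Big|\sum_{i\in I}z_iv_i\Big|^2\ge(1-C\sqrt\eta)\sum_{i\in I}z_i^2 .
\end{equation}
Thus $W_1$ and $W_2$ are spanned by vectors with entries $0,\pm1$ and disjoint supports.

Next, $N(Q)\le H(Q)<2$, so $Q$ is integral. If $Q\ne0$, then \eqref{eq:orth} gives $H(Q)^2\ge1+(2e)^{-2}$, a contradiction. So $Q=0$ and $W=W_1\oplus W_2^\perp$. Being indecomposable, $W$ is principal.
\end{proof}

\subsection{The summation}
We bound the sum of $w^{n/4}$ over all $S_1,W_1,W_2,(\ell_i)$ and $Q$. The matrices $\Sigma_\alpha$ do not depend on $Q$. By Lemma \ref{lem:count} and \eqref{eq:delta}, the sum over $Q$ is at most
\[
2^k(\beta_1\beta_2)^{n/4-k}\le2^k(\beta_1\beta_2)^{n/5}.
\]
The space $W_\alpha$ is determined by $I$ and by the rational matrix $U$ which expresses all other rows through $(v_i)_I$. Let $\eps=n^{-9/10}$ and $H'(U)=N(U)\det(1+\eps U^TU)^{1/2}$. Since $N(U)=[\Gamma:\sum_I\Z v_i]$,
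\[
\Delta^2H'(U)^2=\det\Big(\sum_{i\in I}v_i\otimes v_i+\eps\sum_{j\notin I}v_j\otimes v_j\Big)\le e^{\eps kR^2}\prod_{i\in I}m_i^2\prod_{j\notin I}\rho_j^2 .
\]
To see the inequality, divide $v_i$ by $m_i$ and $v_j$ by $\rho_j$. By Cauchy--Binet, this costs at most the two products. The new matrix has trace at most $r_\alpha+\eps kR^2$, hence determinant at most $e^{\eps kR^2}$.

Together with \eqref{eq:beta}, this gives $\beta_\alpha\le e^{\eps kR^2}H'(U)^{-1}\prod_i\rho_i^{-1}$. We sum over $U$ by Lemma \ref{lem:count}. For each $i$ we have $\sum_{\ell_i}\rho_i^{-n/5}\le n^C$, and there are at most $C^k$ choices of index sets. Therefore
\[
\sum w^{n/4}\le n^{Ck}e^{n\eps kR^2}\le\exp(Cn^{13/15}).
\]
By Lemma \ref{lem:gap}, the other factor $w^{n/4}$ in \eqref{eq:w} is at most $\exp(-cn^{9/10})$. As $13/15<9/10$, Proposition \ref{pro:cum} follows. \qed

\medskip
Let $q(t)=e^{2t}-1-2t$. The main terms in Proposition \ref{pro:cum} have the generating function
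\[
\Psi(f)=\frac12\int q(f)+\frac12\int q(\wh f\,)-\int f^2 .
\]
A moment of order $k$ is a sum of at most $k^k$ products of cumulants. The cumulants of order one vanish, and those of order $j$ are at most $n^{Cj}$. So for admissible $f,g$ and $j+l\le n^{2/3}$,
\begin{equation}\label{eq:moments}
\E\,X(g)^jX(f)^l=\partial_s^j\partial_t^l\,e^{\Psi(sg+tf)}\big|_{s=t=0}+O\big(e^{-n^{4/5}}\big).
\end{equation}

\section{The reflection and the cut-offs}\label{sec:cut}

\subsection{Reduction to a compact interval}
We remove from the Gaussian the parts which see short vectors of $L$ or of $L^*$:
\[
\varphi_y=\gamma_y-\chi\gamma_y-\wh{\chi\gamma_{1/y}} .
\]
This preserves the reflection, that is, $\wh\varphi_y=\varphi_{1/y}$. We obtain
\begin{equation}\label{eq:split}
X_L(\gamma_y)=X_L(\varphi_y)+X_L(\chi\gamma_y)+X_{L^*}(\chi\gamma_{1/y}).
\end{equation}

\begin{lemma}\label{lem:cutoff}
Suppose that both $\Lambda=L$ and $\Lambda=L^*$ satisfy
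\begin{equation}\label{eq:goal}
\sum_{v\in\Lambda\setminus\{0\}}\chi(v)<\frac12\qquad\text{and}\qquad X_\Lambda(\varphi_y)<0\quad(1\le y\le e).
\end{equation}
Then \eqref{eq:main} holds for all lattices near $L$.
\end{lemma}

\begin{proof}
We have $\chi\ge\frac12$ where $V\le M$. So all non-zero vectors of $\Lambda$ have $V>M$, and hence $m>1$. Let $\gamma$ be the value of $\gamma_y$ at $V=M$. For every $y>0$ we get $X_\Lambda(\chi\gamma_y)\le\gamma(1-M)/2<0$. By \eqref{eq:split}, $X_\Lambda(\gamma_y)<0$ on $[1,e]$. This inequality and the condition $m>1$ persist near $L$.

For the right cut-off, note that $y^{n/2}e^{-\pi y|v|^2}$ decreases for $y\ge e/m(v)^2$. Thus $y^{n/2}(\Theta_\Lambda(y)-1)$ decreases on $[e,\infty)$ and stays below $1$. The range $y<1$ follows from $X_L(\gamma_y)=X_{L^*}(\gamma_{1/y})$.
\end{proof}

\subsection{The test functions}
For $1\le y\le e$, put
\[
\sigma_y=\|(1-\chi)\gamma_y\|_2,\qquad a_y=\frac{(1-\chi)\gamma_y}{\sigma_y},\qquad b_y=\frac{\chi\gamma_{1/y}}{\sigma_y},\qquad f_y=\frac{\varphi_y}{\sigma_y}.
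\]
Then $\|f_y\|_2\le1+\|b_y\|_2$, and
\begin{equation}\label{eq:fy}
f_y=a_y-\wh b_y,\qquad\wh f_y=\wh a_y-b_y=\sigma_y^{-1}\big((1-\chi)\gamma_{1/y}-\wh{\chi\gamma_y}\big).
\end{equation}

Let $m_0=1+O(n^{-1}\log n)$ be the value of $m$ at $u=0$. Put $y_0=e/(2m_0^2)$ and $u_y=\frac n2\log(y_0/y)$. In the variable $u$, all Gaussians are translates of one profile:
\[
G_y(u):=V^{1/2}\gamma_y=G(u-u_y),\qquad G(u)=G(0)\exp\Big(\frac u2-\frac n4\big(e^{2u/n}-1\big)\Big).
\]
Here $\int G^2=1$ and $\int G\asymp n^{1/4}$, and $G\asymp n^{-1/4}$ for $|u|\le\sqrt n$. The maximum of $G_y$ is at $u_y$, and
\begin{equation}\label{eq:logG}
(\log G_y)'=\frac12-\frac{ym^2}{e},\qquad(\log G_y)''\le-\frac1n\quad\text{for }u\ge u_y .
\end{equation}
The point $u_1\asymp n$ corresponds to $m=\sqrt{e/2}<1.17$.

\begin{lemma}\label{lem:profile}
The following hold uniformly for $1\le y\le e$.
\begin{enumerate}[(i)]
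\item We have $1\ge\sigma_y\ge c\sup_{u\ge0}G_y\ge C^{-n}$ and $V^{1/2}a_y\le C\min\{1,e^u\}$. For $u\ge u_1$, also $V^{1/2}a_y\le Ce^{-(u-u_1)^2/(2n)}$.
\item We have $V^{1/2}b_y\le e^{-cn}\min\{e^{u/8},e^{-u}\}$ and $(1-\chi)\gamma_{1/y}\le e^{-cn}\sigma_y$.
\item We have $\int(1+m^4)\chi\gamma_y\,dx\le n^C\sigma_y$ and $\int_{m\le1/2}\gamma_y\,dx\le e^{-cn}\sigma_y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{eq:logG}, $G_y$ varies by a bounded factor on the unit interval to the right of its maximum on $[0,\infty)$. There $1-\psi\ge\frac12$, which bounds $\sigma_y$ from below. The other claims follow from \eqref{eq:logG}, its consequence $G_y(u)\le G_y(0)e^{|u|}$, and the decay of $1-\psi$.

(ii) We claim that $G_{1/y}(0)\le e^{-cn}\sigma_y$. For $y\le y_0$ this holds because $u_{1/y}\ge u_1$ and $\sigma_y\ge cG(0)$. For $y=e^\tau\ge y_0$ we have $0.3\le\tau\le1$ and
\[
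\log\frac{G_y(0)}{G_{1/y}(0)}=\frac n2\Big(\tau-\frac{\sinh\tau}{y_0}\Big)\ge cn,
\]
since $\sinh\tau\le1.18\tau$ and $y_0\ge1.35$. The claim gives (ii), because $\frac18\le(\log G_{1/y})'\le\frac12$ for $u\le0$ and the upper bound holds for all $u$.

(iii) We have $(\log V\gamma_y)'\ge1-m^2$, so $V\gamma_y/(me^{(1-m^2)/2})^n$ increases with $u$. Hence $V\gamma_y\le C\sqrt M\,\sigma_y\,(me^{(1-m^2)/2})^n$ for $u\le0$. For $u\ge0$ we use the decay of $\psi$.
\end{proof}

\begin{lemma}\label{lem:adm}
The functions $\chi$, $\chi_*$, $f_y$ and $\partial_yf_y$, for $1\le y\le e$, are admissible. Where $m\ge\frac12$, we have $|f_y|\le C$ and $|\wh f_y|+|\wh\chi|\le e^{-cn}$.
\end{lemma}

\begin{proof}
The second statement follows from \eqref{eq:fy}, \eqref{eq:F3} and Lemma \ref{lem:profile}.

For the first, note that $\dot\gamma_y=-y\gamma_y$ and $\dot\chi=-em^{-2}\kappa(u)^2$. The latter decays faster than every exponential in $|u|$. Moreover, $|\partial_y\gamma_y|\le n(1+m^2)\gamma_y$ on $[1/e,e]$, and $|\partial_y\sigma_y|\le n^C\sigma_y$ by Lemma \ref{lem:profile}(i). So the derivatives cost only powers of $n$ in the estimates below.

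For $m\le1$, use \eqref{eq:F1}, Lemma \ref{lem:profile} and the last expression in \eqref{eq:fy}. For $1\le m\le R$, use \eqref{eq:F2} with $h=a_y,b_y,\chi,\chi_*$. In each case both $\sup V^{1/2}h$ and $\int(1+m^4)V^{1/2}h\,du$ are at most $n^C$.

Now let $m\ge R$. The terms without a Fourier transform are at most $C^nm^{-2n}$. Consider $h=(1-\chi)\gamma_y$ with $1/e\le y\le e$. By \eqref{eq:psi}, it is a superposition of the functions $m^a\gamma_y$ with $a=(3+\mathrm it)n$. The Laplacian $\nabla^2$ maps $m^a\gamma_y$ to a combination of $m^{a-2}\gamma_y$, $m^a\gamma_y$ and $m^{a+2}\gamma_y$. Its coefficients are $O(n(1+|t|)^2)$ as long as $|a|\le5n(1+|t|)$. After $n$ steps,
\[
\int(1+m^2)\,|\nabla^{2n}h|\,dx\le(Cn)^n\int e^{-ct^{40}}(1+|t|)^{2n}\,dt\le(Cn)^nR^n .
\]
The same bound holds for $\partial_yh$. It also holds for $\chi$ and $\chi_*$, where for $m\ge1$ we use \eqref{eq:psi} with $-u$ in place of $u$.

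We apply \eqref{eq:F1} to $\nabla^{2n}h$ and obtain $|\wh h|+|\dot{\wh h}|\le C^nR^nm^{-2n}$. Since $\sigma_y\ge C^{-n}$ and $m\ge R\to\infty$, all terms are below $R^nm^{-3n/2}$.
\end{proof}

\section{The remaining interval}\label{sec:interval}

We construct a probability measure on lattices for which \eqref{eq:goal} is likely.

\subsection{The weight}
Consider the measure on $[1/y_0,y_0]$ given by
\[
d\tau(y)=\sqrt M\Big(\sqrt n\,\frac{dy}y+n^{1/4}\delta_{y_0}+n^{1/4}\delta_{1/y_0}\Big).
\]
It is invariant under $y\mapsto1/y$. Put $T(u)=\int G_y(u)\,d\tau(y)$, so that
\[
\frac{T(u)}{\sqrt M}=\frac2{\sqrt n}\int_0^{2u_1}G(u-u')\,du'+n^{1/4}G(u)+n^{1/4}G(u-2u_1).
\]
The properties of $G$ give $T\le C\sqrt M$ and $\int T^2\,du\le CM\sqrt n$. They also give
\begin{equation}\label{eq:T}
T\ge c\sqrt M\,n^{-1/4}\ \text{ on }[0,2u_1],\qquad T\ge c\sqrt M\ \text{ on }[0,\sqrt n].
\end{equation}
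Define
\[
g=2\log M\,(\chi_*+\wh{\chi_*})+\int\varphi_y\,d\tau(y).
\]
This function is admissible and $\wh g=g$. We can write $g=g_++\wh h$, where
\[
g_+=2\log M\,\chi_*+(1-\chi)V^{-1/2}T,\qquad h=2\log M\,\chi_*-\chi V^{-1/2}T .
\]
We have $0\le g_+\le2\log M+C$ and $\|h\|_1\le CM^2\log M$. The squared $L^2$ norms of $g_+$, $h$ and $g$ are $O(M\sqrt n)$. By \eqref{eq:F3} and \eqref{eq:F4},
\begin{equation}\label{eq:h}
|\wh h|\le e^{-cn}\quad(m\ge\tfrac12),\qquad|\wh h|\le e^{-cn}m^{-n/2}\quad(m\le\tfrac54).
\end{equation}
The ball $m<\frac12$ has volume less than $2^{-n}$, and $\|g\|_\infty=o(n)$. So this ball contributes $O(e^{-cn})$ to every integral below.

Let $K=\lceil n^{3/5}\rceil$ and
\[
P(L)=\sum_{j=0}^{2K}\frac{(-X_L(g))^j}{j!}.
\]
Taylor polynomials of even degree of the exponential function are positive. Hence $\tilde\E F=\E(PF)/\E P$ is the mean for a probability measure $\tilde{\mathbb P}$.

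\begin{lemma}\label{lem:tilt}
For admissible $f$ and fixed $l$,
\[
\tilde\E\,X(f)^l=\partial_t^l\exp\Big(\sum_{j\ge1}c_j(f)\frac{t^j}{j!}\Big)\Big|_{t=0}+O\big(e^{-\sqrt n}\big),
\]
where
\begin{align*}
c_1(f)&=\int f\,(e^{-2g}-1)+\int\wh f\,q(-g),\\
c_2(f)&=2\int(f^2+\wh f^{\,2})e^{-2g}-2\int f^2,\\
c_j(f)&=2^{j-1}\int(f^j+\wh f^{\,j})e^{-2g}\qquad(j\ge3).
\end{align*}
Moreover, $c_j(\wh f\,)=c_j(f)$ for all $j$.
\end{lemma}

\begin{proof}
Let $s,t$ be complex, with $|s|=2$ and $|t|=n^{-C}$ for a large $C$. Since $|q(z)|\le2|z|^2e^{2|z|}$,
\[
|\Psi(sg+tf)|\le CM^8\cdot M\sqrt n=Cn^{0.59}.
\]
Expand $\partial_t^le^{\Psi(sg+tf)}|_{t=0}$ in powers of $s$. By Cauchy's estimate, the terms of degree above $2K$ contribute $O(e^{-K})$ at $s=-1$. So \eqref{eq:moments} gives
\[
\E\,P\,X(f)^l=\partial_t^le^{\Psi(tf-g)}\big|_{t=0}+O(e^{-K}).
\]
Since $q\ge0$ on $\R$, we have $\Psi(-g)\ge-\|g\|_2^2\ge-Cn^{0.51}$. We may therefore divide by the case $l=0$. The numbers $c_j(f)$ are the derivatives of $\Psi(tf-g)$ at $t=0$, and each is bounded by a power of $n$. The formulas and the symmetry follow from $\wh g=g$ and Parseval's identity.
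\end{proof}

\subsection{Short vectors}
By Lemmas \ref{lem:adm} and \ref{lem:tilt}, for both $\Lambda=L$ and $\Lambda=L^*$,
\[
\tilde\E\sum_{v\in\Lambda\setminus\{0\}}\chi(v)=\int\chi\,e^{-2g_+}+o(1).
\]
We have $g_+\ge\log M$ where $V\le M^2$, and $\chi\le C(M/V)^3$ everywhere. So the integral is $O(1/M)$. By Markov's inequality, the first condition in \eqref{eq:goal} holds with $\tilde{\mathbb P}$-probability $1-o(1)$.

\subsection{The bias}

\begin{lemma}\label{lem:bias}
Uniformly for $1\le y\le e$, we have $c_1(f_y)\le-c\sqrt M$, and $c_j(f_y)=O_j(1)$ for $j\ge2$.
\end{lemma}

\begin{proof}
The functions $f_y$, $\wh f_y$ and $e^{-2g}$ are bounded on $m\ge\frac12$, and $\|f_y\|_2\le2$. This proves the claim for $j\ge2$.

The second integral in $c_1(f_y)$ is $O(e^{-cn})$ by Lemma \ref{lem:adm}. In the first we may replace $f_y$ by $a_y$, because $\|b_y\|_2\le e^{-cn}$. We may also replace $g$ by $g_+$. Indeed, \eqref{eq:h} and Lemma \ref{lem:profile}(i) give
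\[
\int a_y|\wh h|\,dx\le e^{-cn}\int V^{1/2}a_y\,du+\|a_y\mathbf 1_{m\ge5/4}\|_2\,\|h\|_2=O(e^{-cn}).
\]
For $u\ge0$ we have $2g_+\ge V^{-1/2}T$, and the right side is bounded. Hence
\[
-c_1(f_y)+o(1)=\int a_y(1-e^{-2g_+})\,dx\ge\frac c{\sigma_y}\int_0^\infty G_y\,T\,du .
\]

If $y\le y_0$, we integrate over $[u_y,u_y+\sqrt n]\subset[0,2u_1]$. There $G_y\ge cn^{-1/4}$. Since $\sigma_y\le1$, the first bound in \eqref{eq:T} gives the claim.

If $y\ge y_0$, then $G_y$ decreases on $[0,\infty)$, and $G_y(u+\sqrt n)\le e^{-1/2}G_y(u)$ there by \eqref{eq:logG}. The half-line $u<0$ contributes $O(G_y(0)^2)$ to $\sigma_y^2$. Therefore
\[
\sigma_y^2\le C\int_0^{\sqrt n}G_y^2\,du\le C\sigma_y\int_0^{\sqrt n}G_y\,du,
\]
and the second bound in \eqref{eq:T} gives the claim.
\end{proof}

\subsection{Interval estimates}
Let $\Lambda$ be $L$ or $L^*$. By Lemmas \ref{lem:adm} and \ref{lem:tilt}, there is a constant $C_1>0$ with
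\[
\tilde\E\int_1^eX_\Lambda(\partial_yf_y)^2\,dy\le n^{C_1}.
\]
With probability at least $1-1/n$, the integral is at most $n^{C_1+1}$. Split $[1,e]$ into $O(n^{C_1+1})$ intervals of length at most $n^{-C_1-1}$. By the Cauchy--Schwarz inequality, $X_\Lambda(f_y)$ then varies by at most $1$ on each of them.

For fixed even $l$, Lemmas \ref{lem:tilt} and \ref{lem:bias} give $\tilde\E\big(X_\Lambda(f_y)-c_1(f_y)\big)^l=O_l(1)$. So at each end point $y$,
\[
\tilde{\mathbb P}\big(X_\Lambda(f_y)\ge-2\big)=O_l(M^{-l/2})=O_l(n^{-l/200}).
\]
We choose $l>200(C_1+1)$ and sum over the end points. With probability $1-o(1)$, we find that $X_\Lambda(f_y)<0$ on all of $[1,e]$.

Thus, for large $n$, both conditions in \eqref{eq:goal} hold for $L$ and $L^*$ with positive probability. Lemma \ref{lem:cutoff} now gives Theorem \ref{thm:main}. \qed

\end{document}
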